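\documentclass[a4paper,12pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{note}[equation]{Remark}

\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}

\title{Infinitely many almost positively curved manifolds in an even dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

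\begin{abstract}
We construct infinitely many pairwise non-homeomorphic simply connected closed $12$-manifolds with positive sectional curvature on an open and dense set. This is the first infinite family of this kind in an even dimension. The same manifolds carry almost positively curved metrics which are not limits of positively curved metrics, even in the $C^0$ topology. Thus the deformation conjecture, read as a statement about perturbations, fails for simply connected manifolds.
\end{abstract}

\section{Introduction}

Positive sectional curvature is more restrictive in even dimensions than in odd ones. An orientable closed manifold of even dimension with $0<\sec\leq 1$ is simply connected \cite{Sy} and has injectivity radius at least $\pi$ \cite{Kl}. By Cheeger's theorem \cite{Ch1}, there are therefore only finitely many such manifolds of a given dimension and bounded diameter. The classical infinite families of positively curved manifolds \cite{AW,Es1,Ba} lie in dimensions $7$ and $13$, and Ottenburger \cite{Ot} has recently found a non-simply connected family in dimension $5$. No infinite family is known in an even dimension.

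A non-negatively curved manifold is \textit{quasi-positively curved} if all two-planes at some point have positive curvature, and is \textit{almost positively curved} if such points form an open and dense set. These conditions allow many more examples, but the contrast between the two parities has persisted. In each dimension $4n-1\geq 7$, Wilking \cite{Wi} found infinitely many almost positively curved generalized Eschenburg spaces. DeVito and West \cite{DW} added infinitely many more, including, for $n\geq 6$, infinitely many which are not homotopy equivalent to a homogeneous space. Their study of torus quotients, however, produces just three examples in dimension $4n-2$. Other even-dimensional examples appear in \cite{PW,Wi,Ta,DeV,DN,GL}, and positively curved metrics have recently been constructed on $S^2\times S^2$, $S^3\times S^3$, and $S^7\times S^7$ \cite{BH,GFL,LP}. Nevertheless, as far as we are aware, only finitely many closed manifolds of any given even dimension were known to admit even quasi-positive curvature.

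Our first main result provides an infinite family.

\begin{theorem}\label{thm:main}
There are infinitely many pairwise non-homeomorphic simply connected closed $12$-manifolds which admit a metric of almost positive sectional curvature. The metrics can be chosen with $\sec\leq 1$ and with uniformly bounded diameter.
\end{theorem}

In particular, the finiteness theorem above becomes false once the curvature is allowed to vanish over a nowhere dense set.

The examples are easy to describe. Let $p$ be an integer, let $q=(q_1,q_2,q_3)$ be integers with $q_1<q_2<q_3$ and $q_1+q_2+q_3=0$, and set $D(\zeta)=\diag(\zeta^{q_1},\zeta^{q_2},\zeta^{q_3})$. The circle acts on $SU(3)\times S^5$ by
\begin{equation}\label{eqn:action}
\zeta\ast(h,v)=\big(D(\zeta)\,h\,D(\zeta),\ \zeta^pD(\zeta)v\big).
\end{equation}
This action is free precisely when $\gcd(q_i,p+q_j)=1$ for all $i$ and $j$. In that case we call $(p,q)$ \textit{admissible} and denote the quotient by $M_{p,q}$.

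\begin{theorem}\label{thm:main2}
For every admissible $(p,q)$, the manifold $M^{12}_{p,q}$ has a non-negatively curved metric for which the points with a zero-curvature plane form a closed set of measure zero.
\end{theorem}

Much of the interest in these curvature conditions comes from the \textit{deformation conjecture} \cite{PW}, according to which a quasi-positively curved metric can be deformed to a positively curved one. Wilking \cite{Wi} gave counterexamples, and Gao and Liu \cite{GL} gave even-dimensional ones. All of these rely on the fundamental group, and the simply connected case has remained open. The recent metrics in \cite{BH,GFL,LP,Ot} are small perturbations of non-negatively curved metrics, and one might hope that every almost positively curved metric on a simply connected manifold can be perturbed in the same way. This is not so.

\begin{theorem}\label{thm:deform}
Let $(p,q)$ be admissible and let $\Lambda>1$. There is an almost positively curved metric $\mathbf g$ on the simply connected manifold $M_{p,q}$ such that no metric $\mathbf g'$ with $\Lambda^{-2}\mathbf g\leq \mathbf g'\leq\Lambda^2\mathbf g$ has positive sectional curvature.
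\end{theorem}

Theorem \ref{thm:deform} does not exclude a positively curved metric far from $\mathbf g$, and we do not know whether any $M_{p,q}$ has one.

Gao and Liu \cite{GL} found orientable even-dimensional almost positively curved manifolds with fundamental group of order $3$. They also noted that the order is bounded in terms of the dimension if the Euler characteristic is non-zero. In general, there is no bound.

\begin{corollary}\label{cor:pi1}
For every positive integer $r$ prime to $6$, there is an orientable closed almost positively curved $12$-manifold with fundamental group $\mathbb{Z}/r\mathbb{Z}$.
\end{corollary}

We briefly explain the proof of Theorem \ref{thm:main2}. Following Wilking \cite{Wi}, we replace $SU(3)$ by two copies of itself. We join the copies on the left by the diagonal subgroup, and on the right by the graph of complex conjugation. To the first of these subgroups we attach a round $S^5$, and to the second we attach $SU(3)$ with Eschenburg's metric \cite{Es1}. The use of an outer automorphism is essential: a generic outer automorphism of $\mathfrak{su}(3)$ fixes only a line, while an inner one fixes an abelian two-plane. The equations for a zero-curvature plane then split into two groups. The first involves only the automorphism, and we bound the dimension of its solution set. For each solution, the second group imposes more conditions on the remaining coordinates of the point than there are parameters available. Estimates of semialgebraic dimension were used for a similar purpose in \cite{GL}.

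The article is organized as follows. In Section \ref{sec:back}, we construct the spaces and their metrics and derive the equations for a zero-curvature plane. Section \ref{sec:point} treats the second group of equations, and Section \ref{sec:planes} treats the first. We prove Theorem \ref{thm:main2} in Section \ref{sec:curv}. Section \ref{sec:circle} contains the proofs of Theorem \ref{thm:deform} and Corollary \ref{cor:pi1}. Finally, in Section \ref{sec:top}, we compute the topological invariants needed for Theorem \ref{thm:main}.

\section{Background}\label{sec:back}

\subsection{The construction of the spaces}

We begin by determining when \eqref{eqn:action} is free.

\begin{proposition}\label{prop:free}
There is an $h\in SU(3)$ with $D(\zeta)hD(\zeta)=h$ if and only if $\zeta^{q_i}=1$ for some $i$. Consequently, the action \eqref{eqn:action} is free if and only if $\gcd(q_i,p+q_j)=1$ for all $i,j\in\{1,2,3\}$. In this case, $p$ and all the $q_i$ are non-zero.
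\end{proposition}

\begin{proof}
Such an $h$ exists if and only if $D(\zeta)$ is conjugate to its inverse. For an element of $SU(3)$, this is equivalent to having $1$ as an eigenvalue. Since $\zeta^pD(\zeta)$ fixes a point of $S^5$ if and only if $\zeta^{p+q_j}=1$ for some $j$, the second statement follows. If $p=0$, freeness forces $q_j=\pm1$ for all $j$. If some $q_i=0$, it forces $p+q_j=\pm 1$ for all $j$. Neither is possible, because the $q_j$ are distinct.
\end{proof}

Each $M_{p,q}$ is simply connected, being the quotient of a simply connected manifold by a free action of a connected group.

\begin{note}\label{rem:family}
Let $k$ be a positive multiple of $6$. Then $p=1$ and $q=(-3k,k,2k)$ are admissible. Indeed, a prime dividing some $q_i$ divides $k$, and so divides no $1+q_j$. We denote the resulting manifold by $M_k$.
\end{note}

\subsection{The metric}\label{sec:metric}

Let $G=SU(3)$ and let $K\cong U(2)$ be the stabilizer of the line $\mathbb{C}e_3$. We equip both groups with the bi-invariant metric given by $\langle X,Y\rangle=-\Tr(XY)$, and we write $\fg=\fk\oplus\fp$ for the orthogonal splitting of the Lie algebra of $G$. Let $S^5\subseteq\mathbb{C}^3$ be the round unit sphere, and give
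$$E=G\times G\times G\times K\times S^5$$
the product metric. The group $G\times G\times K\times S^1$ acts isometrically on $E$ by
$$(a,b,c,\zeta)\cdot(g_1,g_2,g_3,k,z)=\big(ag_1b^{-1},\ ag_2\overline{b}^{\,-1},\ bg_3c^{-1},\ ckD(\zeta)^{-1},\ \zeta^paz\big).$$
The subgroup $G\times G\times K$ acts freely, and its orbits are the fibers of the map
$$E\rightarrow G\times S^5,\qquad (g_1,g_2,g_3,k,z)\mapsto\big((g_1g_3k)^{-1}g_2\,\overline{g_3k},\ (g_1g_3k)^{-1}z\big).$$
We obtain a submersion metric on $G\times S^5$ which does not depend on $(p,q)$. The induced circle action on $G\times S^5$ is \eqref{eqn:action}. So, for admissible $(p,q)$, there is a metric on $M_{p,q}$ making $\pi:E\rightarrow M_{p,q}$ a Riemannian submersion. It has non-negative curvature by O'Neill's formula \cite{On}. This is the metric of Theorem \ref{thm:main2}.

We describe points of $M_{p,q}$ using the map
$$\rho:G\times G\times S^5\rightarrow M_{p,q},\qquad \rho(h,g,z)=\pi(I,h,g,I,z)=[(g^{-1}h\overline{g},\,g^{-1}z)],$$
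which is a surjective submersion. The redundant variable $g$ will allow us to separate the curvature conditions.

For a unit vector $f\in\mathbb{C}^3$, or the line it spans, set
$$P_f=i\left(ff^\ast-\tfrac13I\right)\in\fg.$$
For $z\in S^5$, let $\fm_z\subseteq\fg$ be the orthogonal complement of the isotropy algebra at $z$. Thus $X\in\fm_z$ if and only if the compression of $X$ to $z^\perp$ is a scalar. Let $Q=i\diag(q_1,q_2,q_3)$. Finally, given $h\in G$, define an automorphism $\tau$ of $\fg$ and two linear maps $C,F:\fg\oplus\fg\rightarrow\fg$ by
$$\tau Y=\overline{h^{-1}Yh},\qquad C(X,Y)=X+Y,\qquad F(X,Y)=X+\tau Y.$$

\begin{proposition}\label{prop:curvature}
If there is a zero-curvature plane at $\rho(h,g,z)$, then there is a two-dimensional subspace $\sigma\subseteq\fg\oplus\fg$ with all of the following properties.
\begin{enumerate}
\item The two projections of $\sigma$ to $\fg$ and the space $F(\sigma)$ are abelian, and $\dim C(\sigma)\leq1$.
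\item $C(\sigma)\subseteq\fm_z$.
\item The projection of $\Ad_{g^{-1}}F(\sigma)$ to $\fk$ is abelian.
\item $\langle F(v),\Ad_gQ\rangle+\frac32p\,\langle C(v),P_z\rangle=0$ for all $v\in\sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Using right translations, write a tangent vector to $E$ at $(I,h,g,I,z)$ as $(X,Y,Z,W,\xi)$, where $X,Y,Z\in\fg$, $W\in\fk$, and $\xi\in T_zS^5$. Define $\mu(\xi)\in\fg$ by $\langle\mu(\xi),U\rangle=\re(\xi^\ast Uz)$. As $G$ is transitive on $S^5$, the map $\mu$ is an isomorphism onto $\fm_z$.

The vertical space of $\pi$ is spanned by the vectors
\begin{gather*}
(U,U,0,0,Uz),\qquad (-U,-h\overline{U}h^{-1},U,0,0),\\
(0,0,-\Ad_gV,V,0),\qquad (0,0,0,-Q,ipz),
\end{gather*}
with $U\in\fg$ and $V\in\fk$. Orthogonality to the first three families says that
$$\mu(\xi)=-C(X,Y),\qquad Z=F(X,Y),\qquad W=(\Ad_{g^{-1}}Z)_{\fk}.$$
In particular, a horizontal vector is determined by $(X,Y)$, and $C(X,Y)\in\fm_z$. Since $Q\in\fk$ and $iz=\frac32P_zz$, orthogonality to the last vector is the equation in condition 4.

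By O'Neill's formula, a zero-curvature plane lifts to a horizontal zero-curvature plane. Let $\sigma$ consist of the $(X,Y)$-components of this lift. Every factor of $E$ is non-negatively curved. Hence, the projection of the lift to each of the four group factors is abelian, and its projection to $T_zS^5$ has dimension at most one. This gives conditions 1 and 3.
\end{proof}

\subsection{Conventions}

All sets whose dimension we estimate are semialgebraic, and dimension always means real dimension. We use the following standard facts \cite{BCR}. A semialgebraic map does not increase dimension. The dimension of its domain is at most the dimension of its image plus the largest dimension of a fiber. A semialgebraic subset of positive codimension in a manifold has measure zero.

The two-dimensional abelian subspaces of $\fg$ are its Cartan subalgebras. A Cartan subalgebra is determined by three mutually orthogonal lines in $\mathbb{C}^3$, which we call its \textit{eigenlines}. The Cartan subalgebras therefore form a $6$-dimensional set. A non-zero $X\in\fg$ is \textit{regular} if its eigenvalues are distinct, and then its centralizer is a Cartan subalgebra. Otherwise, $X$ is a multiple of some $P_f$, and its centralizer consists of the elements preserving the line $f$.

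\section{The conditions on the point}\label{sec:point}

In this section, we regard $\sigma$ as fixed and determine how strongly conditions 2, 3, and 4 of Proposition \ref{prop:curvature} restrict $z$ and $g$.

\begin{lemma}\label{lem:z}
Let $X\in\fg$ be non-zero. Then $\{z:X\in\fm_z\}$ has codimension at least $3$ in $S^5$. Moreover, if $X\in\fm_z$ and $\langle X,P_z\rangle=0$, then $\det X=0$.
\end{lemma}

\begin{proof}
We may assume $-iX=\diag(\lambda_1,\lambda_2,\lambda_3)$ with $\lambda_1\geq\lambda_2\geq\lambda_3$ and $\lambda_1>\lambda_3$. Suppose the compression of $-iX$ to $z^\perp$ is a scalar. By interlacing of eigenvalues, this scalar is $\lambda_2$. Then $H=-iX-\lambda_2I$ is non-zero and has the form $zv^\ast+vz^\ast$, so $z$ lies in the image of $H$. It follows that $z_2=0$.

Since $X$ is traceless, we also have
$$\lambda_1|z_1|^2+\lambda_3|z_3|^2=z^\ast(-iX)z=-2\lambda_2.$$
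Together with $|z_1|^2+|z_3|^2=1$, this determines $|z_1|$ and $|z_3|$. Thus $z$ lies in a torus of dimension at most $2$. For the last statement, note that $\langle X,P_z\rangle=z^\ast(-iX)z=-2\lambda_2$.
\end{proof}

\begin{lemma}\label{lem:g1}
Let $X\in\fg$ be non-zero. Then $\{g:\langle X,\Ad_gQ\rangle=0\}$ has codimension at least $1$ in $G$.
\end{lemma}

\begin{proof}
Because $\fg$ is simple and $Q\neq0$, the adjoint orbit of $Q$ spans $\fg$. So the analytic function $g\mapsto\langle X,\Ad_gQ\rangle$ is not identically zero.
\end{proof}

\begin{lemma}\label{lem:g4}
Let $\ft$ be a Cartan subalgebra and let $\ell:\ft\rightarrow\mathbb{R}$ be linear. Consider the set of $g\in G$ such that the projection of $\Ad_{g^{-1}}\ft$ to $\fk$ is abelian and $\langle X,\Ad_gQ\rangle=\ell(X)$ for all $X\in\ft$. This set has codimension at least $4$ in $G$.
\end{lemma}

\begin{proof}
After a left translation, we may assume that $\ft$ consists of diagonal matrices. The first step is Eschenburg's \cite{Es1}. Let $X,Y$ be a basis of $\Ad_{g^{-1}}\ft$. Since $(G,K)$ is a symmetric pair, $[X_{\fp},Y_{\fp}]=-[X_{\fk},Y_{\fk}]=0$. As $G/K=\mathbb{C}P^2$ has rank one, $X_{\fp}$ and $Y_{\fp}$ are linearly dependent. Thus, $ge_3$ is an eigenvector of a non-zero element of $\ft$, and so one of its entries vanishes. The three possibilities differ by a permutation of the rows of $g$, so we assume $g_{33}=0$.

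Set $s=|g_{31}|^2$ and $t=|g_{13}|^2$. Since $g$ is unitary,
$$\big(|g_{ij}|^2\big)=\begin{bmatrix}(1-s)(1-t)&s(1-t)&t\\(1-s)t&st&1-t\\s&1-s&0\end{bmatrix}.$$
The functional $\ell$ determines the diagonal entries $d_1,d_2,d_3$ of $-i\Ad_gQ$, and we compute
$$d_3=sq_1+(1-s)q_2,\qquad d_1-d_2=(2t-1)\big(q_3-(1-s)q_1-sq_2\big).$$
Because $q_1<q_2<q_3$, these equations determine $s$ and $t$.

Given $s$ and $t$, the third column of $g$ lies in a torus of dimension at most $2$. Once it is chosen, the first column lies in its orthogonal complement and has a third entry of prescribed length, so it too lies in a torus of dimension at most $2$. The second column is then determined. Hence, the set has dimension at most $4$.
\end{proof}

\section{The conditions on the plane}\label{sec:planes}

We now turn to condition 1 of Proposition \ref{prop:curvature}, which involves neither $g$ nor $z$. For fixed $h$, let $\mathcal{S}$ denote the set of two-planes $\sigma\subseteq\fg\oplus\fg$ satisfying this condition.

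\subsection{Generic outer automorphisms}

The automorphism $\tau$ is conjugation by the antiunitary map $\kappa(f)=\overline{h^{-1}f}$ of $\mathbb{C}^3$. In particular,
\begin{equation}\label{eqn:tauP}
\tau P_f=-P_{\kappa f},
\end{equation}
and $\kappa$ carries the eigenlines of a Cartan subalgebra $\ft$ to those of $\tau\ft$. We note that $\kappa^2=h^Th^{-1}\in G$.

\begin{definition}
An element $h\in G$ is \textit{generic} if $h^Th^{-1}$ has three distinct eigenvalues and non-zero trace.
\end{definition}

A rotation in $SO(3)$ through a small non-zero angle is generic. Hence, the non-generic elements form a proper algebraic subset of $G$, which has measure zero. For the rest of this section, $h$ is a fixed generic element.

For a line spanned by a unit vector $f$, set $c(f)=|f^\ast\kappa f|\in[0,1]$. The eigenvalues of $-i(P_f+P_{\kappa f})$ are
\begin{equation}\label{eqn:eig}
\tfrac13+c(f),\qquad\tfrac13-c(f),\qquad-\tfrac23.
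\end{equation}

\begin{lemma}\label{lem:generic}
The following statements hold.
\begin{enumerate}
\item There is exactly one line $f_0$ with $c(f_0)=1$, that is, with $\kappa f_0=f_0$.
\item There is exactly one Cartan subalgebra $\ft_0$ with $\tau\ft_0=\ft_0$.
\item The fixed space of $\tau$ is spanned by a regular element $R\in\ft_0$.
\item In $\mathbb{C}P^2$, we have $\dim\{c=0\}\leq2$ and $\dim\{c=\frac13\}\leq3$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\kappa$ takes the $\lambda$-eigenspace of $\kappa^2$ to the $\overline{\lambda}$-eigenspace. So the eigenvalues of $\kappa^2$ are $1,\lambda,\overline{\lambda}$ with $\lambda\notin\mathbb{R}$. If $f_0,f_+,f_-$ are the corresponding eigenlines, then $\kappa$ fixes $f_0$ and exchanges $f_+$ and $f_-$. A line fixed by $\kappa$ is an eigenline of $\kappa^2$, which proves the first statement.

Let $\ft_0$ have eigenlines $f_0,f_+,f_-$. It is preserved by $\tau$. Conversely, if $\tau\ft=\ft$, then $\kappa^2$ acts on the eigenlines of $\ft$ by an even permutation. This is not a $3$-cycle, since $\Tr\kappa^2\neq0$. So it is trivial, and $\ft=\ft_0$.

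A vector fixed by $\tau$ commutes with $\kappa^2$, so lies in $\ft_0$. By \eqref{eqn:tauP}, $\tau$ fixes the regular element $R=P_{f_+}-P_{f_-}$ and negates $P_{f_0}$. This gives the third statement.

Finally, $f\mapsto\overline{f^\ast\kappa f}$ is a complex quadratic form which does not vanish on $f_0$, so $\{c=0\}$ is a conic. The function $c^2$ is analytic and non-constant, as $c(f_0)=1$ and $c(f_+)=0$. So its level sets have dimension at most $3$.
\end{proof}

We will need two exceptional sets of Cartan subalgebras. Let $\mathcal{T}$ consist of those $\ft$ which share an eigenline with $\tau\ft$. Let $\mathcal{T}'$ consist of those $\ft$ having an eigenline orthogonal to an eigenline of $\tau\ft$. Clearly $\mathcal{T}\subseteq\mathcal{T}'$.

\begin{lemma}\label{lem:special}
We have $\dim\mathcal{T}\leq2$ and $\dim\mathcal{T}'\leq4$.
\end{lemma}

\begin{proof}
A Cartan subalgebra is determined by two of its eigenlines, and those with one prescribed eigenline form a $2$-dimensional set.

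If $\ft\in\mathcal{T}$, there is a line $f$ for which $f$ and $\kappa f$ are both eigenlines of $\ft$. Either $f=f_0$, or $c(f)=0$ and $\ft$ is determined by $f$. Each case gives at most $2$ dimensions.

If $\ft\in\mathcal{T}'$, it has eigenlines $e,f$ with $e\perp\kappa f$. If $e=f$, then $c(f)=0$, which gives at most $2+2$ dimensions. The case $f=f_0$ gives $2$ dimensions. Otherwise, $e$ is orthogonal to the distinct lines $f$ and $\kappa f$, so $\ft$ is determined by $f\in\mathbb{C}P^2$.
\end{proof}

\subsection{Dimension estimates}

Since $\dim C(\sigma)\leq1$, every $\sigma\in\mathcal{S}$ contains a non-zero vector of the form $(X,-X)$. We first consider the case where $X$ is not regular.

\begin{lemma}\label{lem:singular}
Suppose $\sigma\in\mathcal{S}$ contains $(P_f,-P_f)$, where $f\neq f_0$. Let $n$ be the line orthogonal to $f$ and $\kappa f$.
\begin{enumerate}
\item If $c(f)>0$, then $\sigma$ is spanned by $(P_f,-P_f)$ and a vector $(A,B)$ with $A,\tau B\in\mathbb{R}P_n$.
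\item If $c(f)=0$, then for every $(A,B)\in\sigma$, both $A$ and $\tau B$ lie in the Cartan subalgebra with eigenlines $f,\kappa f,n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(A,B)\in\sigma$. Both $A$ and $B$ commute with $P_f$, so $A$ preserves $f$ and $\tau B$ preserves $\kappa f$. In addition, $A+\tau B$ commutes with $S:=F(P_f,-P_f)=P_f+P_{\kappa f}$.

Suppose $0<c(f)<1$. By \eqref{eqn:eig}, $S$ is regular, so its centralizer is spanned by $S$ and $P_n$. After subtracting a multiple of $(P_f,-P_f)$ from $(A,B)$, we may assume that $A+\tau B\in\mathbb{R}P_n$. Since $P_n$ preserves both $f$ and $\kappa f$, so do $A$ and $\tau B$. These lines are distinct and not orthogonal, so $A$ and $\tau B$ act as scalars on their span. That is, they are multiples of $P_n$.

If $c(f)=0$, then $S=-P_n$, so $A+\tau B$ preserves $n$. We write matrices in an orthonormal basis adapted to $f,\kappa f,n$. Above the diagonal, $A$ can be non-zero only in position $(2,3)$, and $\tau B$ only in position $(1,3)$. Both of these entries of $A+\tau B$ vanish, so $A$ and $\tau B$ are diagonal.
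\end{proof}

\begin{proposition}\label{prop:six}
We have $\dim\mathcal{S}\leq6$.
\end{proposition}

\begin{proof}
Consider first the planes containing some $(P_f,-P_f)$. By Lemma \ref{lem:singular}, when $0<c(f)<1$, the plane lies in a $3$-dimensional space determined by $f$. This gives at most $4+1$ dimensions. When $c(f)=0$, it lies in a $4$-dimensional space determined by $f$, giving at most $2+2$ dimensions. When $f=f_0$, it lies in the sum of two copies of the centralizer of $P_{f_0}$. This space has dimension $8$, and the two-planes in it through a given vector form an $\mathbb{R}P^6$.

It remains to consider the planes containing $(X,-X)$ with $X$ regular. Such a plane lies in $\ft\oplus\ft$, where $\ft$ is the centralizer of $X$. Fix $\ft$ and define
$$\beta:\ft\otimes\ft\rightarrow\fg,\qquad\beta(A\otimes B)=[A,\tau B].$$
If $(A_1,B_1),(A_2,B_2)$ is a basis of $\sigma$, set $\omega=A_1\otimes B_2-A_2\otimes B_1$. Up to scale, $\omega$ depends only on $\sigma$. Since $F(\sigma)$ is abelian,
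$$0=[A_1+\tau B_1,A_2+\tau B_2]=\beta(\omega).$$

We claim that $\omega\neq0$ and that at most two of our planes give the same line $\mathbb{R}\omega$. In a basis $(X,-X),(A,Y-A)$, we have
$$\omega=X\otimes Y+A\otimes X-X\otimes A.$$
If $Y=0$, then $\sigma$ is the antidiagonal of $\ft\oplus\ft$, and $\omega$ is non-zero and skew. If $Y\neq0$, the symmetric part of $\omega$ is the non-zero symmetric product of $X$ and $Y$. By unique factorization, this leaves at most two choices for the line $\mathbb{R}X$. Given $X$, the symmetric part determines $Y$, and the skew part then determines $A$ modulo $X$. This determines $\sigma$ and proves the claim. Hence, the planes belonging to $\ft$ form a set of dimension at most $\dim\ker\beta-1$.

Next, we claim that $\dim\ker\beta\leq1$ unless $\ft\in\mathcal{T}'$. Any two-dimensional complex subspace of $\mathbb{C}^2\otimes\mathbb{C}^2$ contains a non-zero decomposable tensor, because the determinant has a non-trivial zero on it. So, if $\dim\ker\beta\geq2$, there are non-zero commuting matrices $A\in\ft\otimes\mathbb{C}$ and $B\in\tau\ft\otimes\mathbb{C}$. Each is normal and not scalar, so each has a simple eigenvalue. The corresponding eigenspaces are eigenlines of $\ft$ and of $\tau\ft$. The orthogonal projections onto these lines are polynomials in $A$ and in $B$, so they commute. The two lines are therefore equal or orthogonal, and $\ft\in\mathcal{T}'$ in either case.

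Thus, the $\ft\notin\mathcal{T}'$ contribute at most $6+0$ dimensions. If $\ft\in\mathcal{T}'$ and $\ft\neq\ft_0$, then $\tau\ft\neq\ft$, so $\beta\neq0$. By Lemma \ref{lem:special}, these contribute at most $4+2$ dimensions. Finally, $\ft_0$ contributes at most $3$.
\end{proof}

When $C$ or $F$ has smaller rank on $\sigma$, there are fewer conditions on $(g,z)$, and we need better estimates. We divide $\mathcal{S}$ into five types. Call $\sigma$ \textit{degenerate} if it contains a non-zero vector in $\ker C\cap\ker F$.

\begin{itemize}
\item[(i)] $\sigma$ is degenerate and $C(\sigma)=0$.
\item[(ii)] $\sigma$ is degenerate and $\dim C(\sigma)=1$.
\item[(iii)] $C(\sigma)=0$ and $\dim F(\sigma)=2$.
\item[(iv)] $\sigma$ is not degenerate and $\dim C(\sigma)=\dim F(\sigma)=1$.
\item[(v)] $\dim C(\sigma)=1$ and $\dim F(\sigma)=2$.
\end{itemize}

These exhaust $\mathcal{S}$, because $\dim C(\sigma)+\dim F(\sigma)\geq2$ when $\sigma$ is not degenerate.

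\begin{proposition}\label{prop:first3}
There is only one plane of type (i), and $F$ does not vanish on it. The planes of type (ii) and those of type (iii) form sets of dimension at most $2$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:generic}, a degenerate plane contains $(R,-R)$. As $R$ is regular, the plane lies in $\ft_0\oplus\ft_0$. Hence, the degenerate planes lie in an $\mathbb{R}P^2$. The only one with $C(\sigma)=0$ is the antidiagonal, and $F(P_{f_0},-P_{f_0})=2P_{f_0}\neq0$.

A plane of type (iii) is the antidiagonal of $\ft\oplus\ft$ for some Cartan subalgebra $\ft$. By Lemma \ref{lem:special}, it suffices to show that $\ft\in\mathcal{T}$. We apply Lemma \ref{lem:singular} to an eigenline $f\neq f_0$ of $\ft$. If $c(f)>0$, there is a non-zero $A\in\ft$ with $A,\tau A\in\mathbb{R}P_n$, so $n$ is an eigenline of both $\ft$ and $\tau\ft$. If $c(f)=0$, then $\kappa f$ is an eigenline of both.
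\end{proof}

\begin{proposition}\label{prop:typeiv}
The planes of type (iv) for which the determinant vanishes on $C(\sigma)$ form a set of dimension at most $3$.
\end{proposition}

\begin{proof}
A plane of type (iv) is spanned by a vector $(X,-X)\in\ker C$ and a vector $(-\tau Y,Y)\in\ker F$. Here $X$ commutes with both $Y$ and $\tau Y$, and $C(\sigma)$ is spanned by $Y-\tau Y$.

Suppose first that $Y$ is not regular, so that we may take $Y=P_f$. Then $Y-\tau Y=P_f+P_{\kappa f}$. By \eqref{eqn:eig}, its determinant vanishes only if $c(f)=\frac13$. In that case, $X$ preserves the distinct non-orthogonal lines $f$ and $\kappa f$, which determines it up to scale. So $\sigma$ is determined by $f$, and Lemma \ref{lem:generic} gives at most $3$ dimensions.

Now suppose $Y$ is regular, with centralizer $\ft$. Then $X\in\ft\cap\tau\ft$. If $\ft=\ft_0$, the lines $\mathbb{R}X$ and $\mathbb{R}Y$ give at most $2$ dimensions. Otherwise, $\ft$ and $\tau\ft$ are distinct, so their intersection is a line containing no regular element. It is therefore spanned by $P_f$ for a common eigenline $f$. Thus $\ft\in\mathcal{T}$, and $\ft$ determines $\mathbb{R}X$. Together with the choice of $\mathbb{R}Y\subseteq\ft$, this gives at most $2+1$ dimensions.
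\end{proof}

\section{Almost positive curvature}\label{sec:curv}

We now combine the last two sections. For each type of plane, the table compares an upper bound for the dimension of the planes which can occur with a lower bound for the number of conditions each one imposes on $(g,z)$.

\begin{center}
\begin{tabular}{c|c|c|c}
\textbf{Type} & \textbf{Proposition} & \textbf{Dimension} & \textbf{Codimension in $G\times S^5$}\\
\hline\hline
(i) & \ref{prop:first3} & $0$ & $1$\\ \hline
(ii) & \ref{prop:first3} & $2$ & $3$\\ \hline
(iii) & \ref{prop:first3} & $2$ & $4$\\ \hline
(iv) & \ref{prop:typeiv} & $3$ & $4$\\ \hline
(v) & \ref{prop:six} & $6$ & $7$
\end{tabular}
\end{center}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Fix a generic $h$. For $\sigma\in\mathcal{S}$, let $\mathcal{B}_\sigma\subseteq G\times S^5$ be the set of $(g,z)$ satisfying conditions 2, 3, and 4 of Proposition \ref{prop:curvature}. We verify that the codimension of $\mathcal{B}_\sigma$ is at least the number in the last column.

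For type (i), condition 4 says that $\Ad_gQ$ is orthogonal to $F(\sigma)\neq0$, and Lemma \ref{lem:g1} applies. For type (ii), we use condition 2 and Lemma \ref{lem:z}. For type (iii), $F(\sigma)$ is a Cartan subalgebra, and by conditions 3 and 4, Lemma \ref{lem:g4} applies with $\ell=0$.

For type (iv), choose a basis $v_1,v_2$ of $\sigma$ with $C(v_1)=0$ and $F(v_2)=0$. Condition 2 confines $z$ to a set of codimension at least $3$. Condition 4 for $v_1$ confines $g$ to a set of codimension at least $1$. Moreover, since $p\neq0$, condition 4 for $v_2$ says that $\langle C(v_2),P_z\rangle=0$. By Lemma \ref{lem:z}, $\mathcal{B}_\sigma$ is therefore empty unless $\det C(v_2)=0$. So only the planes of Proposition \ref{prop:typeiv} can occur.

For type (v), condition 2 again confines $z$ to a set of codimension at least $3$. The map $F$ is an isomorphism from $\sigma$ to a Cartan subalgebra. For each fixed $z$, condition 4 prescribes the restriction of $\langle\,\cdot\,,\Ad_gQ\rangle$ to this subalgebra. By condition 3 and Lemma \ref{lem:g4}, $g$ then lies in a set of codimension at least $4$.

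In every row of the table, the codimension exceeds the dimension. Hence,
$$\dim\{(\sigma,g,z):\sigma\in\mathcal{S},\ (g,z)\in\mathcal{B}_\sigma\}<\dim(G\times S^5),$$
and the union of all the $\mathcal{B}_\sigma$ has measure zero.

Let $\mathcal{Z}\subseteq M_{p,q}$ be the set of points having a zero-curvature plane, which is closed. By Proposition \ref{prop:curvature}, $\rho^{-1}(\mathcal{Z})$ meets $\{h\}\times G\times S^5$ in a set of measure zero for every generic $h$. Fubini's theorem shows that $\rho^{-1}(\mathcal{Z})$ has measure zero. As $\rho$ is a surjective submersion, so does $\mathcal{Z}$. In particular, the complement of $\mathcal{Z}$ is open and dense.
\end{proof}

\section{An almost free circle action}\label{sec:circle}

Scalar multiplication on the $S^5$ factor of $E$ is isometric and commutes with the action of Section \ref{sec:metric}. It descends to the isometric circle action $w\cdot[(h,v)]=[(h,wv)]$ on $M_{p,q}$.

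\begin{lemma}\label{lem:almostfree}
If $w\in S^1$ fixes a point of $M_{p,q}$, then $w^{q_1q_2q_3}=1$. In particular, all isotropy groups are finite.
\end{lemma}

\begin{proof}
If $w$ fixes $[(h,v)]$, there is a $\zeta$ with $D(\zeta)hD(\zeta)=h$ and $\zeta^pD(\zeta)v=wv$. The second equation shows that $w$ is a power of $\zeta$. By Proposition \ref{prop:free}, $\zeta^{q_i}=1$ for some $i$, and $q_1q_2q_3\neq0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pi1}]
For the manifold $M_6$ of Remark \ref{rem:family}, we have $q=(-18,6,12)$. So the $r$-th roots of unity act freely and isometrically whenever $r$ is prime to $6$. They preserve orientation because they lie in a connected group. The quotient has the required properties.
\end{proof}

Now let $(M,\mathbf g_0)$ be any closed Riemannian manifold with an isometric circle action having finite isotropy groups, and let $W$ be the action field. The Cheeger deformation \cite{Ch2} $\mathbf g_t$ is the quotient metric on $(M\times S^1)/S^1\cong M$, where the circle factor has length $2\pi/\sqrt{t}$. It agrees with $\mathbf g_0$ on $W^\perp$, keeps $W$ orthogonal to this space, and satisfies $\mathbf g_t(W,W)\leq1/t$. A horizontal two-plane in $M\times S^1$ projects to a two-plane in $M$. So, by O'Neill's formula, $\mathbf g_t$ is almost positively curved whenever $\mathbf g_0$ is.

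Theorem \ref{thm:deform} is thus a consequence of Lemma \ref{lem:almostfree} and the following local form of Synge's argument \cite{Sy}.

\begin{proposition}\label{prop:synge}
Suppose, in addition, that $M$ is orientable and of even dimension, and let $\Lambda>1$. For all sufficiently large $t$, no metric $\mathbf g'$ with $\Lambda^{-2}\mathbf g_t\leq\mathbf g'\leq\Lambda^2\mathbf g_t$ has positive sectional curvature.
\end{proposition}

\begin{proof}
We first define a winding number for short loops. Let $m\geq1$ be a common multiple of the orders of the isotropy groups. By the slice theorem, $M$ has a finite cover by invariant open sets $U_i$ carrying smooth maps $\varphi_i:U_i\rightarrow S^1$ with $\varphi_i(w\cdot x)=w^m\varphi_i(x)$. Choose an invariant partition of unity $\chi_i$ subordinate to this cover, and set $V_i=\{\chi_i>0\}$.

The functions $\chi_i$ and $\varphi_i/\varphi_j$ are invariant. Therefore, the $\mathbf g_t$-norms of their differentials are independent of $t$. These norms are bounded on $M$ and on $V_i\cap V_j$, respectively. It follows that there is a $\delta>0$, independent of $t$, such that every Lipschitz loop $\gamma$ of $\mathbf g_t$-length less than $\delta$ has the following two properties. First, $\gamma$ lies in some $V_i$. Second, if it lies in $V_i\cap V_j$, then $(\varphi_i/\varphi_j)\circ\gamma$ has degree zero.

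For such loops, the integer $\nu(\gamma)=\deg(\varphi_i\circ\gamma)$ is well defined. It is locally constant in the uniform topology, and it vanishes on constant loops. On the other hand, a loop $w\mapsto w\cdot x$ has $\mathbf g_t$-length at most $2\pi/\sqrt t$ and, for large $t$, has $\nu=m$.

Take $t$ so large that $2\pi\Lambda/\sqrt t\leq\delta/(2\Lambda)$, and let $\mathbf g'$ be as in the statement. Loops of $\mathbf g'$-length at most $\delta/(2\Lambda)$ have $\mathbf g_t$-length at most $\delta/2$, and some of them have $\nu\neq0$. By the Arzel\`a--Ascoli theorem, there is a $\mathbf g'$-shortest one, $\gamma$, among those with $\nu\neq0$. It is not constant. Since $\nu$ is locally constant, no nearby loop is shorter. So $\gamma$ is a closed geodesic of $\mathbf g'$ which locally minimizes length.

Parallel transport around $\gamma$ is an orientation preserving isometry of the odd-dimensional normal space, so $\gamma$ has a closed parallel unit normal field $N$. The second variation of length in this direction is $-\int_\gamma\sec(\gamma',N)$. This must be non-negative, so $\mathbf g'$ is not positively curved.
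\end{proof}

\section{The topology of the examples}\label{sec:top}

It remains to distinguish infinitely many of the $M_{p,q}$. They all have the same cohomology ring, so we use the first Pontryagin class. In particular, we do not claim infinitely many homotopy types among them.

\begin{proposition}\label{prop:topology}
Let $(p,q)$ be admissible. Then $M_{p,q}$ has the integral cohomology ring of $\mathbb{C}P^2\times SU(3)$. If $u$ generates $H^2(M_{p,q})$, then $u^2$ generates $H^4(M_{p,q})\cong\mathbb{Z}$, and
$$p_1(M_{p,q})=\big(4(q_1^2+q_2^2+q_3^2)+3p^2\big)u^2.$$
\end{proposition}

\begin{proof}
We use the Serre spectral sequence of the fibration $G\times S^5\rightarrow M_{p,q}\rightarrow BS^1$. Write $H^\ast(BS^1)=\mathbb{Z}[u]$ and $H^\ast(G\times S^5)=\Lambda(x_3,x_5,y_5)$. The circle acts on $G$ as a biquotient action with left weights $q$ and right weights $-q$. By Eschenburg's computation \cite{Es2}, the generators $x_{2j-1}$ can be chosen to transgress to $(s_j(q)-s_j(-q))u^j$, where $s_j$ is the $j$-th elementary symmetric polynomial. The class $y_5$ transgresses to the Euler class of the representation on $\mathbb{C}^3$. Thus
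$$dx_3=0,\qquad dx_5=2q_1q_2q_3\,u^3,\qquad dy_5=(p+q_1)(p+q_2)(p+q_3)\,u^3.$$
Since $q_1+q_2+q_3=0$, some $q_i$ is even. Admissibility then shows that the two coefficients of $u^3$ are relatively prime. Hence $E_\infty\cong\mathbb{Z}[u]/(u^3)\otimes\Lambda(x_3,x_5')$, where $x_5'$ is a suitable combination of $x_5$ and $y_5$. The cohomology is torsion free, so classes of odd degree square to zero, and the ring is as claimed.

Let $L$ be the complex line bundle associated to $G\times S^5\rightarrow M_{p,q}$, so $c_1(L)=\pm u$. The quotient of $T(G\times S^5)$ by the circle is $TM_{p,q}\oplus\mathbb{R}$. In the right trivialization of $TG$, the circle acts on $\fg$ by $\Ad_{D(\zeta)}$. Also, $TS^5\oplus\mathbb{R}$ is equivariantly isomorphic to $S^5\times\mathbb{C}^3$. So $TM_{p,q}$ is stably isomorphic, as a real bundle, to
$$\bigoplus_{i<j}L^{q_i-q_j}\ \oplus\ \bigoplus_jL^{p+q_j}.$$
Its first Pontryagin class is $u^2$ times
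$$\sum_{i<j}(q_i-q_j)^2+\sum_j(p+q_j)^2=3\sum_jq_j^2+\sum_jq_j^2+3p^2,$$
where we have used $q_1+q_2+q_3=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider the simply connected manifolds $M_k$ of Remark \ref{rem:family}. They are almost positively curved by Theorem \ref{thm:main2}. By Proposition \ref{prop:topology}, $p_1(M_k)$ is $56k^2+3$ times a generator of $H^4(M_k)\cong\mathbb{Z}$. Rational Pontryagin classes are homeomorphism invariants \cite{No}, so the $M_k$ are pairwise non-homeomorphic.

All the $M_k$ are Riemannian quotients of one fixed metric on $G\times S^5$, so their diameters are uniformly bounded. Let $U$ be the Killing field on $G\times S^5$ generating \eqref{eqn:action} for $p=0$ and $q=(-3,1,2)$, and let $W$ be the one generating scalar multiplication on $S^5$. The vertical space of $G\times S^5\rightarrow M_k$ is spanned by the nowhere vanishing field $U_k=U+\frac1kW$. By O'Neill's formula, the sectional curvature of $M_k$ is at most
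$$\max\sec_{G\times S^5}+3\max\frac{|\nabla U_k|^2}{|U_k|^2}.$$
The fields $U_k$ converge smoothly to $U$, which has no zeros by the first statement of Proposition \ref{prop:free}. So this expression is bounded independently of $k$. Rescaling all the metrics by a single constant gives $\sec\leq1$.
\end{proof}

\end{document}
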